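\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\Bimod}{\operatorname{Bimod}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\LL}{\mathcal{L}}
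\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Mixing rates of multimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider topologically exact maps of the circle or the interval with negative Schwarzian derivative and any number of non-flat turning points. We characterize those that preserve an absolutely continuous probability measure with super-polynomial decay of correlations. The condition is of Diophantine type: a critical neighbourhood of size $r$ must cover the phase space in time $r^{-o(1)}$, and it must fail to be periodic by a relative amount at least $r^{o(1)}$. Stretched exponential mixing has a similar characterization. Both properties are therefore quasisymmetric invariants, and they are topological invariants when the critical orders are fixed even integers. The proof rests on an estimate that holds for all these maps: Lebesgue measure concentrates near the critical points at most polynomially fast.
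\end{abstract}

\maketitle

\section{Introduction}

A smooth map of the circle or the interval is \emph{stochastic} if it preserves an absolutely continuous probability measure, or \emph{acip}. Since Jakobson proved that such maps are abundant \cite{Ja}, much work has gone into recognizing them and finding how fast they mix.

Most sufficient conditions ask that derivatives grow along the critical orbits, see for instance \cite{BLS} and \cite[Chapter V]{MS}. The weakest of them is the \emph{large derivatives} condition: $|(f^n)'(v)|$ tends to infinity, or is eventually large enough, at every critical value $v$. Bruin, Rivera-Letelier, Shen and van Strien proved that it gives an acip \cite{BRSS}. When the derivatives tend to infinity, Rivera-Letelier and Shen proved that the acip mixes super-polynomially \cite{RS}. They also bound the mixing rate in terms of the shrinking of pullbacks, provided that a ``badness exponent'' is small enough. Growth of derivatives is not necessary, even for exponential mixing.

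Other conditions come from the combinatorics. For unimodal maps see \cite{B1,MN} and the recent paper \cite{O}. Crovisier, Guarino and Palmisano \cite{CGP} studied bimodal circle maps whose rotation interval has irrational endpoints. They showed that such a map is stochastic exactly when two series, built from the closest returns of the critical points, converge, and that a Diophantine condition on the endpoints is enough. Their proof uses that each critical orbit is ordered like an orbit of a rotation.

For arbitrary combinatorics, a characterization is known for exponential mixing. It is equivalent to the topological Collet--Eckmann condition, by Nowicki and Sands \cite{NS} for unimodal maps and Rivera-Letelier \cite{R} for multimodal interval maps. At the other extreme, Bruin showed that the mere existence of an acip is not a topological invariant, even when the critical order is fixed \cite{B2}. In this paper we characterize super-polynomial and stretched exponential mixing, with no restriction on the combinatorics and no assumption on derivatives along critical orbits.

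\subsection{The setting} Let $M$ be the circle or a compact interval, and let $\lambda$ be the Lebesgue measure. The length of an interval $I$ is $|I|$.

\begin{definition} Let $\Mult$ be the set of $C^1$ maps $f:M\to M$ with the following properties.
\begin{description}
\item[(A1)] The critical set $\Crit$ is finite, non-empty and interior to $M$. Near each $c\in\Crit$ one has $f=f(c)+a_c|\psi_c|^{\ell_c}$, where $a_c\ne0$, the \emph{order} $\ell_c>1$ is real, and $\psi_c$ is $C^3$ with $\psi_c(c)=0$ and $\psi_c'(c)=1$.
\item[(A2)] Outside $\Crit$, the map is $C^3$ and has negative Schwarzian derivative.
\item[(A3)] All periodic orbits are hyperbolic repelling, and $f$ is \emph{topologically exact}: every non-degenerate interval is mapped onto $M$ by some iterate.
\end{description}
\end{definition}

\begin{example} The Arnol'd maps $x\mapsto x+\omega+a\sin(2\pi x)$, $a>1/2\pi$, satisfy (A1) and (A2). They satisfy (A3) whenever both endpoints of the rotation interval are irrational \cite{CGP}. Other examples are the non-renormalizable quadratic maps whose periodic orbits are all repelling, restricted to their core interval.
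\end{example}

\subsection{Basic definitions} For an acip $\mu$, let
$$\Cor_\mu(n)=\sup\left|\int\phi\cdot\chi\circ f^n\,d\mu-\int\phi\,d\mu\int\chi\,d\mu\right|,$$
where $\sup|\phi|+\operatorname{Lip}(\phi)\le1$ and $\chi$ is measurable with $|\chi|\le1$. This sequence is non-increasing.

\begin{definition} The measure $\mu$ is \emph{super-polynomially mixing} if $\Cor_\mu(n)=O(n^{-\nu})$ for every $\nu>0$. It is \emph{stretched exponentially mixing} if $\Cor_\mu(n)=O(e^{-n^\nu})$ for some $\nu>0$.
\end{definition}

Let $B(c,s)=\{|\psi_c|<s\}$ be the symmetric neighbourhood of $c\in\Crit$ of \emph{radius} $s$.

\begin{definition} The interval $B=B(c,s)$ is \emph{$\eps$-periodic}, with period $p\ge1$, if $B,f(B),\dots,f^{p-1}(B)$ are pairwise disjoint and $f^p(B)\subset B(c,(1+\eps)s)$.
\end{definition}

Fix a small $r_0>0$. For $0<r\le r_0$ we define two numbers.
\begin{itemize}
\item $D(r)$ is the least $n$ such that $f^n(B(c,r))=M$ for all $c\in\Crit$.
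\item $\eps(r)$ is the infimum of the $\eps\le1$ such that some $B(c,s)$ with $r\le s\le r_0$ is $\eps$-periodic. If there is none, $\eps(r)=1$.
\end{itemize}
By exactness and compactness $\eps(r)>0$. We put
$$\Theta(r)=\max\{D(r),\,1/\eps(r)\}.$$
Since $f$ is Lipschitz, $D(r)$ is at least a constant times $\log(1/r)$. In particular the germ of $\Theta$ at $0$ does not depend on $r_0$.

\subsection{Statements of the main results}

\begin{maintheorem}\label{thmA} Let $f\in\Mult$.
\begin{enumerate}
\item $f$ has a super-polynomially mixing acip if and only if
$$\lim_{r\to0}\frac{\log\Theta(r)}{\log(1/r)}=0.$$
\item $f$ has a stretched exponentially mixing acip if and only if there is $\nu>0$ such that $\Theta(r)\le(\log(1/r))^\nu$ for all small $r$.
\item There is $\eta>0$, depending only on the number and the orders of the critical points, such that $f$ has an acip as soon as $\Theta(r)\le r^{-\eta}$ for all small $r$.
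\end{enumerate}
In these cases the acip is unique, ergodic and equivalent to $\lambda$.
\end{maintheorem}

So there are only two obstructions to fast mixing, and both are classical. A critical neighbourhood may stay small for too long, as happens near a saddle-node \cite{B1,CGP} or for Fibonacci maps of high order \cite{BKNS}. Or it may be almost periodic, as in Johnson's example \cite{Jo}.

\begin{maintheorem}\label{thmB} In the class $\Mult$, having a super-polynomially mixing acip and having a stretched exponentially mixing acip are invariant under quasisymmetric conjugacy. If the critical orders are even integers, both properties are invariant under every topological conjugacy that preserves the orders.
\end{maintheorem}

The second assertion uses the rigidity theorem of Clark and van Strien \cite{CS}. For earlier invariance results, concerning stronger conditions, see \cite{LS,R}.

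The main step is the following estimate, which needs no Diophantine condition.

\begin{maintheorem}\label{thmC} For every $f\in\Mult$ there are $C_f,A,\kappa>0$ such that
$$\lambda\big(f^{-m}(B(c,r))\big)\le C_f\,m^Ar^\kappa\qquad\text{for all }c\in\Crit,\ m\ge1,\ r\le r_0.$$
The exponents $A$ and $\kappa$ depend only on the number and the orders of the critical points.
\end{maintheorem}

Finally, let $\Bimod$ be the class of \cite{CGP}. It consists of the bimodal degree one circle maps with non-flat critical points and repelling periodic orbits whose rotation interval $[\rho^-,\rho^+]$ has irrational endpoints. Let $q_n^\pm$ be the denominators of the convergents of $\rho^\pm$.

\begin{maincorollary}\label{corD} Let $f\in\Bimod$ satisfy (A1) and (A2), and let $\ell$ be its largest critical order. If $\rho^-$ and $\rho^+$ are Diophantine with an exponent $\beta>0$ such that $(1+\beta)^2<1+1/\ell$, then $f$ has a super-polynomially mixing acip. If $\log q_n^\pm=O(n)$, which holds for almost every rotation interval, the acip is stretched exponentially mixing.
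\end{maincorollary}

\begin{remark} The exponent $\eta$ is not optimized. In view of \cite{B2}, one cannot expect a quasisymmetrically invariant condition that is equivalent to the existence of an acip. We do not treat inflection points, or maps without negative Schwarzian derivative.
\end{remark}

To prove Theorem \ref{thmC} we follow an orbit through a nest of critical neighbourhoods and compare its moves down with its moves up. This random walk picture goes back to \cite{BKNS}. Our nest is a variant of those in \cite{KSS,AKLS}: each interval is a pullback of the previous one with boundedly many folds, and return times grow geometrically. Such a nest need not stop near a prescribed scale. We show that it can be made to do so with at most one exceptional step for each critical point. An ordinary step costs a constant factor and an exceptional step costs a power of the time, so the total loss is polynomial. The same nest then bounds the tail of the induced Markov map of Przytycki and Rivera-Letelier \cite{PR}, and Young's theorem \cite{Y} gives the mixing rate. For the converse, a local form of Theorem \ref{thmC} shows that an almost periodic interval keeps its mass for a long time.

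\subsection{Organization of the paper} Section \ref{prelim} contains the distortion estimates and real bounds. The nest is built in Section \ref{nests}, and the local form of Theorem \ref{thmC} is proved in Section \ref{visits}. Section \ref{markov} studies the induced Markov map, and Section \ref{traps} gives lower bounds for correlations. The three theorems are deduced in Section \ref{proofs}. Corollary \ref{corD} is proved in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Notations and definitions} Fix $f\in\Mult$ and let $k=\#\Crit$. The letters $C$ (large) and $\beta$ (small) denote positive constants that depend only on $k$ and the critical orders, and may change from line to line. Likewise $\Psi$ denotes a function $t\mapsto C\max\{t^\beta,t^{1/\beta}\}$. Constants written $C_f$ may also depend on $f$ and on objects fixed with it. For intervals $Y\subset W$ we set
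$$\sigma(Y,W)=|Y|/\dist(Y,\partial W).$$
Exactness implies that periodic points are dense and that
\begin{equation}\label{noper}
\text{no non-degenerate interval $I\ne M$ satisfies $f^n(I)\subset I$ with $n\ge1$.}
\end{equation}

A \emph{chain} is a sequence $(W_i)_{i=0}^n$ of open intervals in which $W_i$ is a component of $f^{-1}(W_{i+1})$. We call $W_0$, or the pair $(W_0,n)$, a \emph{pullback} of $W_n$. The \emph{order} of the chain is the number of $i<n$ such that $W_i$ contains a critical point $e$. The corresponding points $f^{n-i}(e)\in W_n$ are its \emph{critical values}.

An interval of given length covers $M$ in bounded time. Hence all members of a chain are as short as we wish, provided that the last one is short enough. We only pull back intervals that are \emph{small} in the following sense: a member of the chain that meets $\Crit$ has the form $B(e,s)$, and on it $1/2\le\psi_e'\le2$ and $s|\psi_e''|\le1$.

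If $M$ is an interval, we extend $f$ to a slightly larger interval, keeping (A2) and adding no critical point. Chains are then taken for the extension, along orbits in $M$. They still stay short. Indeed, within two iterates an exterior interval attached to $\partial M$ either covers a definite part of $M$, or becomes attached to a repelling periodic endpoint, where it grows until it leaves the domain.

\subsection{Nice intervals} An open interval $Q$ is \emph{nice} if the forward orbit of $\partial Q$ avoids $Q$. Suppose that $n\ge1$ is the first positive time with $f^n(x)\in Q$. The pullback $(W,n)$ of $Q$ containing $x$ is the \emph{entry domain} $\LL_x(Q)$. It is a \emph{return domain} if $x\in Q$. The following facts are immediate from the definition.
\begin{itemize}
\item Pullbacks of $Q$ are nice. If two of them meet, the one with the larger time is contained in the other.
\item The entry domains are the components of $\bigcup_{n\ge1}f^{-n}(Q)$.
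\item In the chain of an entry domain, $W_0,\dots,W_{n-1}$ are pairwise disjoint, and so are $W_1,\dots,W_n$. Its order is thus at most $k$.
\end{itemize}
A \emph{critical interval} is a small nice interval $Q=B(c,s)$. Its \emph{principal nest} is $Q^0=Q$, $Q^{i+1}=\LL_c(Q^i)$, where $Q^{i+1}=\emptyset$ if $c$ does not return to $Q^i$. We write $p(Q)$ for the return time of $c$. We write $\Sigma(Q)$ for the supremum of $\sigma(Y,Q)$ over the return domains $Y$.

\subsection{Koebe principle} Put $\alpha=\min\{1,\min_c(\ell_c-1)\}$.

\begin{lemma}\label{koebe} Let $(W_i)_{i=0}^n$ be a chain of order at most $3k$.
\begin{enumerate}
\item[(a)] If $Y'\subset W_0$ and $Y\subset W_n$ are intervals with $f^n(Y')\subset Y$, then $\sigma(Y',W_0)\le\Psi(\sigma(Y,W_n))$.
\item[(b)] Let $E$ be a union of at most $3k+1$ intervals $Y$ with $\sigma(Y,W_n)\le t$. The proportion of $W_0$ that is mapped into $E$ is at most $Ct^\beta$. The proportion mapped outside $E$ is at least $C^{-1}(1+t)^{-C}$.
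\item[(c)] Let $J\subset W_0$ be an interval with $\sigma(f^n(J),W_n)\le C$, and rescale $J$ and $f^n(J)$ affinely to unit length. Then $f^n|J$ has $C^{1+\alpha}$ norm at most $C$. Its derivative has modulus at least $\zeta^C/C$ at every $x$ such that $f^i(x)\notin B(e,\zeta s)$ whenever $i<n$ and $W_i=B(e,s)$.
\end{enumerate}
\end{lemma}

\begin{proof} The map $f^n$ is a composition of at most $3k$ folds and $3k+1$ diffeomorphisms between members of the chain. It is enough to prove (a) and (c) for each factor.

If $L,R$ are the components of $W\setminus Y$, the cross-ratio $|Y||W|/(|L||R|)$ lies between $\sigma$ and $2\sigma+\sigma^2$, where $\sigma=\sigma(Y,W)$. A diffeomorphism with negative Schwarzian derivative does not decrease this cross-ratio \cite[Section IV.1]{MS}. For the fold $t\mapsto|t|^\ell$ a direct computation gives the bound $4\ell\max\{\sigma,\sigma^{1/\ell}\}$. This proves (a).

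By (a), in (c) all the numbers $\sigma(f^i(J),W_i)$ are bounded. The inverse $g$ of a diffeomorphic factor with range $W$ satisfies $|g''/g'|\le2/\dist(\cdot,\partial W)$, since $|g'|^{-1/2}$ is concave. The map $|t|^\ell$, restricted to any interval and rescaled, is bounded in $C^{1+\alpha}$. Outside $B(e,\zeta s)$, the derivative of a fold is at least $\zeta^{\ell_e-1}/C$ times its supremum on $B(e,s)$. This proves (c).

In (b), the preimage of $E$ is a union of $N\le C$ intervals with $\sigma(\cdot,W_0)\le\Psi(t)$. This gives the first bound. Now move from one endpoint of $W_0$ to the other. Crossing one of these intervals multiplies the distance travelled by at most $1+\Psi(t)$. So their complement has measure at least $(1+\Psi(t))^{-N}|W_0|$.
\end{proof}

\subsection{Geometrical estimates} The next statements are variants of known real bounds, see \cite{SV} and the references there. They use the classical smallest interval argument, which \eqref{noper} makes very short.

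\begin{lemma}\label{order} Let $(W_i)_{i=0}^n$ be a chain and $U\subset W_0$. If $W_n$ contains none of the sets $f^i(U)$, $0<i<n$, the chain has order at most $k$.
\end{lemma}

\begin{proof} Suppose that $W_i$ and $W_j$ contain the same critical point, with $i<j<n$. They are nested, and \eqref{noper} forces $W_i\subset W_j$. Then $f^{n-j+i}(U)\subset W_n$, a contradiction.
\end{proof}

\begin{lemma}\label{space} Let $U$ be an interval such that $f(U),\dots,f^n(U)$ are pairwise disjoint, and let $T\supset f^n(U)$ be small and open. There is a pullback $(T_0,j)$ of $T$, with $1\le j\le n$, such that $U\subset T_0$ and $\sigma(U,T_0)\le\Psi(1+\sigma(f^n(U),T))$.
\end{lemma}

\begin{proof} Among the intervals $U_i=f^i(U)\subset T$, $1\le i\le n$, choose $U_j$ with $\sigma(U_j,T)$ minimal. Let $G$ be its neighbourhood of size $\frac13\min\{|U_j|,\dist(U_j,\partial T)\}$. Another $U_i$ inside $G$ would have $\sigma(U_i,T)\le\sigma(U_j,T)/2$, so there is none. By Lemma \ref{order}, the pullback of $G$ along the orbit of $U$ has order at most $k$. Now apply Lemma \ref{koebe}(a).
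\end{proof}

\begin{corollary}\label{bounds} There is $\delta=1/C$ with the following property. If $U=B(c,s)$ is small and $U,f(U),\dots,f^n(U)$ are pairwise disjoint, $n\ge1$, then $f^n(U)\not\subset B(c,(1+\delta)s)$.
\end{corollary}

\begin{proof} If $\sigma(f^n(U),T)\le1$, the pullback given by Lemma \ref{space} contains $B(c,(1+\delta_0)s)$, with $\delta_0=1/C$. For $T=B(c,(1+\delta_0)s)$ this contradicts \eqref{noper}. But for $\delta=\delta_0/5$, every interval $Y\subset B(c,(1+\delta)s)\setminus U$ has $\sigma(Y,T)\le1$.
\end{proof}

\begin{lemma}\label{scales} For every small $s$ there is a critical interval $B(c,s')$ with $s\le s'\le Cs$.
\end{lemma}

\begin{proof} Write $\|x\|=|\psi_c(x)|$. The set of radii $s>0$ for which $B(c,s)$ is nice is closed. It accumulates at $0$, because the point of a periodic orbit closest to $c$ bounds a nice interval. Let $(s_1,s_2)$ be a gap of this set, and let $Q=B(c,s_2)$.

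Every point of $I=\{s_1<\psi_c<s_2\}$ returns to $Q$. So $I$ lies in one return domain $Y$, with return map $g$. If $\|g(x)\|=\|x\|$ for some $x\in I$, or if $\|g(x)\|>\|x\|$ for all $x\in I$, then $B(c,\|x\|)$ is nice. Hence $\|g(x)\|<\|x\|$ on $I$. Also $c\notin Y$, for otherwise $Y=Q$, against \eqref{noper}.

Suppose $s_2>4s_1$, and let $I'=\{s_1<\psi_c<2s_1\}$. Since $c\notin Y$ we have $\sigma(I',Y)\ge1/4$. Since $g(I')\subset B(c,2s_1)$ we have $\sigma(I',Y)\le\Psi(Cs_1/s_2)$. So $s_2\le Cs_1$.
\end{proof}

\begin{corollary}\label{macro} If $Q'\subset Q$ are critical intervals and the orbit of $x$ enters $Q'$ at a positive time, then $\sigma(\LL_x(Q'),\LL_x(Q))\le\Psi(\sigma(Q',Q))$.
\end{corollary}

\begin{proof} Lemma \ref{space}, with $U=\LL_x(Q')$ and $T=Q$, gives the bound $\Psi(1+\sigma(Q',Q))$. This is enough unless $\sigma=\sigma(Q',Q)$ is small. In that case Lemma \ref{scales} provides at least $C^{-1}\log(1/\sigma)$ critical intervals between $Q'$ and $Q$, each with at least twice the radius of the previous one. Each of their entry domains at $x$ contains a definite scaled neighbourhood of the previous one. This gives the bound $C\sigma^\beta$.
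\end{proof}

\section{Nests of critical intervals}\label{nests}

In Sections \ref{succsec} and \ref{cascsec}, $Q$ is a critical interval around $c$ with $Q^1\ne\emptyset$.

\subsection{Successors}\label{succsec} A \emph{successor} of $Q$ is a pullback $(Q',t)$ of $Q$ with $t\ge1$ and $c\in Q'$, whose chain has order at most $2k$ and satisfies $W_i\cap Q'=\emptyset$ for $0<i<t$. Thus $Q^1$ is a successor, and it contains all the others.

Suppose that the orbit of $c$ enters $Q\setminus Q^1$, and that its first point $y$ in this set returns to $Q$. We then define
$$\Gamma(Q)=\LL_c(\LL_y(Q)).$$
Its chain to $Q$ consists of two entry chains. So $\Gamma(Q)$ is a successor, and $p(\Gamma(Q))>p(Q)$.

\begin{lemma}\label{succ} If $Q'$ is a successor of $Q$, then $\Sigma(Q')\le\Psi(\sigma(Q',Q))$.
\end{lemma}

\begin{proof} No point of $Q'$ returns to it before time $t$. So $f^t$ maps a return domain of $Q'$ either into $Q'$ or into some $\LL_x(Q')\subset\LL_x(Q)\subset Q$. Apply Corollary \ref{macro} and Lemma \ref{koebe}(a).
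\end{proof}

\subsection{Cascades}\label{cascsec} Let $g=f^{p(Q)}:Q^1\to Q$. Let $S(Q)$ be the set of critical points in the members $W_0,\dots,W_{p(Q)-1}$ of its chain. For $e\in S(Q)$ let $v_e$ be the corresponding critical value, which is the first entry of $e$ into $Q$.

The preimage of an interval under a fold is connected if the interval contains the critical value. Hence $g^{-1}(Q^i)=Q^{i+1}$ whenever $Q^i$ contains all the $v_e$. This cannot hold for all $i$, by \eqref{noper} and because $c$ is not periodic. Let $L=L(Q)\ge0$ be the last index for which $Q^L$ contains all the $v_e$. Then
\begin{equation}\label{flow}
g(Q^i\setminus Q^{i+1})\subset Q^{i-1}\setminus Q^i\qquad\text{for }1\le i\le L.
\end{equation}
The set on the right contains no $v_e$. So each component of $Q^i\setminus\overline{Q^{i+1}}$ is a pullback, of order zero, of a component of $Q^{i-1}\setminus\overline{Q^i}$.

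\begin{lemma}\label{ratio} Let $s_h$ be the radius of $Q^h$, and let $1\le i\le L+1$. If $s_{h+1}\ge\vartheta s_h$ for all $h<i$, then $s_i\ge\vartheta^Cs_0/C$.
\end{lemma}

\begin{proof} We may assume that $s_{i-1}\le\vartheta^2s_0/4$. Let $h$ be the first index with $s_h\le s_0/2$. Then $s_{h+1}\ge\vartheta^2s_0/2\ge2s_{i-1}$. Put $B=B(c,2s_{i-1})$. Lemma \ref{koebe}(c), applied to $J=f(Q^{h+1})$, gives
$$|g(B)|\le Cs_h(s_{i-1}/s_{h+1})^{\ell_c}.$$
On the other hand $g(c)\in Q^{i-1}$ and $g(B)\not\subset B$, so $|g(B)|\ge s_{i-1}/2$. Therefore $(s_{i-1}/s_{h+1})^{\ell_c-1}\ge\vartheta/C$.
\end{proof}

\subsection{The nest}\label{nestsec} Let $N$ be a critical interval around $c$, and let $P\subset N$ be any symmetric neighbourhood of $c$. The \emph{nest from $N$ to $P$} starts with $Q_0=N$. Given $Q_j\supset P$, step $j$ is as follows.
\begin{itemize}
\item If $Q_j^1\not\supset P$, we stop and put $J=j$.
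\item If $\Gamma(Q_j)$ is defined and contains $P$, we put $Q_{j+1}=\Gamma(Q_j)$. The step is \emph{ordinary}.
\item Otherwise we put $Q_{j+1}=Q_j^i$, where $i\le L(Q_j)+1$ is maximal with $Q_j^i\supset P$. The step is \emph{exceptional}.
\end{itemize}

\begin{proposition}\label{nest} The construction stops, and:
\begin{enumerate}
\item[(a)] at most $k$ steps are exceptional;
\item[(b)] if $J\ge1$, then $J\le C\log(2p(Q_{J-1}))$;
\item[(c)] for all $j<J$ except at most $3k+2$, step $j$ is ordinary and $\Sigma(Q_j)\le C$.
\end{enumerate}
\end{proposition}

\begin{proof} (a) Let step $j$ be exceptional, and write $Q=Q_j$ and $L=L(Q)$. Choose $e_j\in S(Q)$ with $v_{e_j}\in Q^L\setminus Q^{L+1}$. We claim that $e_j\notin S(Q_{j'})$ for every $j'>j$ with $Q_{j'}^1\supset P$. The points $e_j$ are then distinct, which gives (a).

Suppose that $e_j\in S(Q_{j'})$. The construction did not stop at $j+1$, so $Q_{j'}\subset Q_{j+1}=Q^{L+1}$. By \eqref{flow}, the orbit of $e_j$ visits $Q\setminus Q^1$ before it enters $Q^{L+1}$. So an intermediate member of the chain from $Q_{j'}^1$ to $Q_{j'}$ meets $Q\setminus Q^1$. This member lies in a return domain of $Q$, hence in $Q\setminus Q^1$. Therefore the orbit of $c$ enters $Q\setminus Q^1$, and returns to $Q$, by time $p(Q_{j'})$. It follows that $\Gamma(Q)$ is defined and contains $Q_{j'}^1\supset P$. So step $j$ was ordinary, a contradiction.

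(b) The times $p_j=p(Q_j)$ do not decrease. They are bounded as long as $Q_j^1\supset P$, since $P$ eventually covers $M$. Let step $j\ge1$ be ordinary. Then $p_{j+1}>p_j$, and the point $f^{p_j}(c)\in Q_{j-1}^1$ needs $p_{j-1}$ iterates to return to $Q_{j-1}$. Hence $p_{j+1}\ge2p_{j-1}$. With (a), this proves (b) and shows that the construction stops.

(c) It is enough to bound $\Sigma(Q_j)$ when steps $j-2$ and $j-1$ are ordinary. Since $p_{j-2}<p_{j-1}$, Corollary \ref{bounds} applies to $U=Q_{j-1}^1$ and $n=p_{j-2}$. It gives $\sigma(Q_{j-1}^1,Q_{j-2})\le C$. So one of $\sigma(Q_{j-1}^1,Q_{j-1})$ and $\sigma(Q_{j-1},Q_{j-2})$ is at most $C$. By Lemma \ref{succ}, a bound on the second implies a bound on the first. As $Q_j\subset Q_{j-1}^1$, the same lemma now gives $\Sigma(Q_j)\le C$.
\end{proof}

\section{Regular visits}\label{visits}

\subsection{Definition} Let $Q$ be a critical interval. A \emph{visit} of $x$ to $Q$ is a time $n\ge0$ with $f^n(x)\in Q$. Let $(W_i)_{i=0}^n$ be the chain with $W_n=Q$ and $x\in W_0$. Let $n^-$ be the preceding visit, or $0$ if there is none.

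\begin{definition} The visit $n$ is \emph{regular} if no $W_i$ with $i<n^-$ meets $\Crit$. This depends only on $(W_0,n)$, which is then called a \emph{regular pullback}.
\end{definition}

The first visit is regular. A regular pullback has order at most $k$, and its critical values are first entries of critical points into $Q$. We will often use the following observation, which holds because the pullback of $Y$ in it has order zero.

\begin{lemma}\label{renew} Let $(W_i)_{i=0}^n$ be any chain with $x\in W_0$. Suppose that $Y=\LL_{f^n(x)}(Q)$ lies in $W_n$ and contains no critical value of the chain. Then the first visit of $x$ to $Q$ after time $n$ is regular, and its pullback lies in $W_0$.
\end{lemma}

\subsection{Moving up the nest} Let $Q'\subset Q$ be critical intervals, and let $(W,n)$ be a regular pullback of $Q'$. A point $x\in W$ \emph{climbs to $Q$} in each of two cases:
\begin{itemize}
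\item $x$ never visits $Q'$ after time $n$;
\item $x$ lies in a regular pullback $(W',n')$ of $Q$ such that $n'>n$, $W'\subset W$ and $f^i(W')\cap Q'=\emptyset$ for $n<i<n'$.
\end{itemize}
Let $u(Q',Q)$ be the infimum, over all regular pullbacks of $Q'$, of the proportion of points that climb.

\begin{lemma}\label{climb}
\begin{enumerate}
\item[(a)] If $Q'$ is a successor of $Q$, then $u(Q',Q)\ge C^{-1}(1+\Sigma(Q))^{-C}$.
\item[(b)] If $2\le i\le L(Q)$, then $u(Q^i,Q^1)\ge C^{-1}\big(1+\sigma(Q^1,Q)+\sigma(Q^{i+1},Q^i)\big)^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof} (a) Let $t$ be the time of the successor. Then $(W,n+t)$ is a pullback of $Q$ of order at most $3k$. Let $E$ be the union of $Q^1$ and of the return domains that contain its critical values. By Lemma \ref{renew}, $x$ climbs if $f^{n+t}(x)\notin E$. Apply Lemma \ref{koebe}(b).

(b) Lemma \ref{koebe}(b) bounds from below the proportion of $W$ that $f^n$ maps outside $\overline{Q^{i+1}}$. Let $W''$ be a component of this set. By Section \ref{cascsec}, $(W'',n+ip(Q))$ is a pullback, of order at most $k$, of a component $I$ of $Q\setminus\overline{Q^1}$. After time $n$ it does not visit $Q^i$ on its way to $I$.

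If $y\in I$ enters $Q^1$, then $\LL_y(Q)\subset I$. So $\sigma(\LL_y(Q^1),I)\le\Psi(\sigma(Q^1,Q))$ by Corollary \ref{macro}. Remove from $I$ the entry domains of $Q^1$ that contain a critical value. By Lemma \ref{renew}, the points of $W''$ mapped into the rest of $I$ climb to $Q^1$. Apply Lemma \ref{koebe}(b) once more.
\end{proof}

\subsection{Moving down the nest} We now prove the local form of Theorem \ref{thmC}.

\begin{proposition}\label{hitting} There are $A,\kappa>0$, depending only on $k$ and the critical orders, with the following property. Let $N=B(c,s)$ be a critical interval and let $X$ be a component of $\bigcup_{n\ge0}f^{-n}(N)$. Then, for $0<\theta<1$ and $m\ge1$,
$$\lambda\{x\in X:\ f^n(x)\in B(c,\theta s)\text{ for some }n\le m\}\le Cm^A\theta^\kappa|X|.$$
\end{proposition}

\begin{proof} We may assume that $\theta$ is small. Let $H=B(c,\theta s)$ and $P=B(c,\sqrt\theta\,s)$, and let $\hit(H)$ be the measure to be estimated. A pullback of a subinterval of $N$ that meets $X$ is contained in $X$.

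\smallskip\noindent\textbf{Step 1. Counting visits.} Let $Q\subset N$ be a critical interval. Call a regular visit $n$ to $Q$ a \emph{descent} if $f^n(x)$ lies in $Q^1$, or in a return domain that contains a critical value of the chain. Let $a(Q)$ be the integral over $X$ of the number of regular visits up to time $m$. Let $b(Q)$ be the same integral for descents. So $a(Q)$ is the total length of the regular pullbacks $(W,n)$ with $W\subset X$ and $n\le m$, and $a(Q)\le(m+1)|X|$. With $\bar\Sigma=\min\{1,\Sigma\}$, Lemma \ref{koebe}(b) gives
\begin{equation}\label{down}
b(Q)\le C\,\bar\Sigma(Q)^\beta a(Q).
\end{equation}

By Lemma \ref{renew}, after a regular visit all visits are regular up to and including the next descent. In particular, if $H\subset Q$, an orbit that enters $H$ does so at a regular visit or after a descent. Hence
\begin{equation}\label{last}
\hit(H)\le C\big(\bar\Sigma(Q)+\sigma(H,Q)\big)^\beta a(Q).
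\end{equation}
For the same reason, if $n$ is a regular visit to $Q$ and $n'\ge n$ is a visit to $Q^1$, there is a descent in $[n,n']$. For a critical interval $Q'\subset Q^1$ we deduce
\begin{equation}\label{balance}
a(Q')\le(m+1)\,b(Q)\qquad\text{and}\qquad u(Q',Q)\,a(Q')\le b(Q).
\end{equation}
Indeed, there is a descent at or before the first visit to $Q'$, which gives the first inequality. If $n_1<n_2$ are regular visits to $Q'$ at which $x$ climbs, there is a regular visit to $Q$ in $(n_1,n_2]$, and hence a descent in $(n_1,n_2]$. So $x$ has at least as many descents as climbing visits, which gives the second inequality.

\smallskip\noindent\textbf{Step 2. The case of a wide gap.} Let $\vartheta=\theta^\gamma$, where $\gamma=1/C$ is chosen in Step 3. Suppose that some critical interval $Q=B(c,s')\subset N$ satisfies $Q^1\cup P\subset B(c,\vartheta s')$.

By Lemma \ref{scales} there is a critical interval $Q''$ with radius comparable to $\vartheta^{1/3}s'$. Take $z$ with $\psi_c(z)=\vartheta^{2/3}s'$. If $z$ returns to $Q''$, then $c\notin\LL_z(Q)$, so Corollary \ref{macro} gives $|\LL_z(Q'')|\le C\vartheta^\beta\dist(z,c)$. In that case replace $z$ by an endpoint of $\LL_z(Q'')$. Now $z$ never returns to $Q''$, and $Q'=B(c,\psi_c(z))$ is a critical interval with radius comparable to $\vartheta^{2/3}s'$.

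If $x\in Q'$ returns to $Q'$, then $\LL_x(Q'')\subset Q'$. By Corollary \ref{macro}, $\Sigma(Q')\le C\vartheta^\beta$. Also $\sigma(H,Q')\le C\vartheta^{1/3}$. So \eqref{last} gives $\hit(H)\le Cm\vartheta^\beta|X|$, as required.

\smallskip\noindent\textbf{Step 3. The remaining case.} Let $(Q_j)_{j=0}^J$ be the nest from $N$ to $P$, with radii $s_j$. Put $\theta_j=s_{j+1}/s_j$ if step $j$ is ordinary, and $\theta_j=1$ otherwise.

Since Step 2 does not apply and $Q_J^1\subset P$, we have $\sqrt\theta\,s\ge\vartheta s_J$. For the same reason Lemma \ref{ratio} applies to each exceptional step, and gives $s_{j+1}/s_j\ge\vartheta^C/C$. There are at most $k$ such steps. So, if $\gamma$ is small enough,
\begin{equation}\label{prod}
\prod_{j<J}\theta_j\le C\theta^{1/4}.
\end{equation}
In particular $J\ge1$. Note also that $\sigma(H,Q_J)\le C\sqrt\theta\le C\theta_{J-1}$.

If $p(Q_{J-1})>m$, no orbit visits $Q_J$ twice by time $m$. Lemma \ref{koebe}(b), applied to the first visits, gives $\hit(H)\le C\theta^\beta|X|$.

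Otherwise $J\le C\log(2m)$, by Proposition \ref{nest}(b). Lemma \ref{succ} gives $\bar\Sigma(Q_{j+1})\le C\theta_j^\beta$ for all $j<J$. By \eqref{balance}, Lemma \ref{climb}(a) and Proposition \ref{nest}(c), we have $a(Q_{j+1})\le Cb(Q_j)$ for all but $3k+2$ values of $j$. For the others we have $a(Q_{j+1})\le(m+1)b(Q_j)$. Combining these with \eqref{down} and \eqref{last}, we get
$$\hit(H)\le C^{J+1}(m+1)^{3k+3}\,|X|\prod_{j<J}\theta_j^\beta.$$
Since $C^{J+1}$ is at most a power of $2m$, the proposition follows from \eqref{prod}.
\end{proof}

\section{Markov properties of the induced map}\label{markov}

\subsection{The induced map}\label{induced} Fix an interior periodic point $q$, of period $\pi$, outside the critical orbits. Let $O$ be a neighbourhood of $q$ on which the local inverse of $f^\pi$ contracts towards $q$. By exactness there are $n_1\ge1$ and $z,z'\in O$ with $f^{n_1}(z)=f^{n_1+1}(z')=q$.

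Let $Z$ be a finite union of interior periodic orbits, disjoint from the critical orbits and from $q$. A \emph{piece} of depth $d$ is a component of $M\setminus f^{-d}(Z)$, and $P_d(x)$ is the one containing $x$. We ignore the countably many preimages of $Z$. Pieces are nested or disjoint, and their lengths tend to zero with the depth. The pieces that avoid $\partial M$ are nice, and $P_d(c)$ is symmetric for $c\in\Crit$ and $d\ge1$.

Take $Z$ so dense that $\hat V=P_0(q)$ is small, and that its pullbacks along the orbits of $z$ and $z'$ have order zero and lie in $O$. Choose $d_0\ge1$ so large that
$$V=P_{d_0}(q)\qquad\text{and}\qquad N_c=P_{d_0}(c),\quad c\in\Crit,$$
have closures disjoint from $Z$, and that each $N_c$ is a critical interval of radius at most $r_0$.

As in \cite{PR}, a time $n\ge1$ is \emph{good} for $x$ if $f^n(x)\in V$ and the pullback of $\hat V$ along the orbit of $x$ has order zero. Let $\tau(x)\le\infty$ be the first good time, and let $F=f^\tau$ on $V$.

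Each branch of each iterate of $F$ is a diffeomorphism from a piece onto $V$, and extends diffeomorphically onto $\hat V$. By the Koebe principle, $F$ is a Markov map with uniformly Lipschitz distortion and exponentially shrinking cylinders. Also $|f^i(x)-f^i(y)|\le C_f|F(x)-F(y)|$ when $x,y$ lie in the domain of one branch and $i\le\tau(x)$.

For large $j$, both $n_1+j\pi$ and $n_1+1+j\pi$ are good for some points of $V$. A good time of a point of $V$ is a sum of values of $\tau$. So these values have greatest common divisor $1$.

Finally, every open interval contains a pullback of $\hat V$ of order zero. To see this, follow a preimage of $q$ in the interval until it reaches $q$, and then follow the orbit of $q$ for a long time.

\begin{proposition}\label{tail} There are $A,\kappa>0$, depending only on $k$ and the critical orders, such that for all small $r$ and all $m\ge\Theta(r)^A$,
$$\lambda\{x\in V:\ \tau(x)>m\}\le C_f\,m^Ar^\kappa.$$
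\end{proposition}

The proof has four steps. We write $D=D(r)$, $\Theta=\Theta(r)$ and $\Lambda=\max|f'|$. A point $x\in V$ is \emph{deep} if its orbit enters some $B(c,2r)$ by time $m$. By Proposition \ref{hitting}, the deep points have measure at most $C_fm^Ar^\kappa$.

\subsection{Step 1. Long stays away from the critical points} Let $D'=KD$, where $K$ is a large integer depending on $f$. Let $\tau^*(x)$ be the first time $n$ that is good, or such that $n\ge D'$ and $f^i(x)\notin\bigcup_cN_c$ for $n-D'\le i\le n$. The set $\{\tau^*\le n\}$ is a union of pieces of depth $n+d_0$.

\begin{lemma}\label{away} The points $x\in V$ that are not deep and satisfy $\tau^*(x)\le m<\tau(x)$ have measure at most $C_fmr$.
\end{lemma}

\begin{proof} Let $\rho=\Lambda^{-D}/C_f$ be such that intervals of length $3\rho$ are small and do not cover $M$ in $D$ iterates. Since $B(c,r)$ does, we have $\rho\le C_fr$.

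Pull back an interval of length $3\rho$ along the orbit of a point that is not deep, for a time $n\le m$. If $B(e,s)$ is a member of the chain, then $f^D(B(e,s))\ne M$. So $s<r$, which is impossible. Hence the chain has order zero. Covering $M$ by intervals of length $\rho$ and using the Koebe principle, we get for every Borel set $E$
$$\lambda\{x\text{ not deep}:\ f^n(x)\in E\}\le C_f\lambda(E)/\rho.$$
Let $E$ be the set of points that avoid $\bigcup_cN_c$ for $D'$ iterates. By Ma\~n\'e's theorem \cite[Theorems III.5.1 and III.2.6]{MS}, $\lambda(E)$ is exponentially small in $D'$. So $\lambda(E)\le\rho^2$ if $K$ is large. Now sum over $n\le m$.
\end{proof}

\subsection{Step 2. The top of the nest} Only finitely many intervals can occur as $Q_0$ or $Q_1$ in a nest that starts from some $N_c$. They are pieces.

\begin{lemma}\label{top} Let $Q$ be one of these intervals and let $(W,n)$ be a regular pullback of $Q$. Then $\tau^*\le n+C_fD$ on a proportion at least $1/C_f$ of $W$.
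\end{lemma}

\begin{proof} The endpoints of $Q$ are non-critical preimages of $Z$. Points within distance $\rho'=\Lambda^{-D'}/C_f$ of $\partial Q$ follow $Z$ for more than $D'$ iterates. So the inequality holds wherever $f^n$ takes values that close to $\partial Q$.

The critical values of the chain belong to a finite set $\mathcal V\subset Q$ that depends only on $Q$. Cover the rest of $Q$ by intervals $I$ with disjoint interiors, as follows. One is a fixed compact interval containing $\mathcal V$ in its interior. Each of the others consists of the points whose distance to one endpoint of $Q$ lies in $[t,2t]$, for some $t\ge\rho'/2$. Then $\sigma(I,Q)\le C_f$.

Since the orbits in $Z$ are repelling, each component of $I\setminus\mathcal V$ is mapped with bounded distortion, in at most $C_fD$ iterates, onto an interval of length at least $1/C_f$. Hence this component contains a pullback of $\hat V$, of order zero and time at most $C_fD$, in which the pullback $Y$ of $V$ has length at least $|I|/C_f$. The points of $W$ mapped into $Y$ have a good time at most $n+C_fD$.

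Let $J$ be a component of $W\cap f^{-n}(I)$. The endpoints of $f^n(J)$ lie in $\partial I\cup\mathcal V$, so $f^n(J)$ contains such an interval $Y$. By Lemma \ref{koebe}(c), with constants that now depend on $f$, a proportion at least $1/C_f$ of $J$ is mapped into $Y$.
\end{proof}

\subsection{Step 3. The number of regular visits} For $d\ge d_0$ with $P_d(c)\supset B(c,2r)$, let $Q(c,d)$ be the last interval of the nest from $N_c$ to $P_d(c)$. It is a piece. Such a depth $d$ is less than $D$, so there are at most $kD$ pairs $(c,d)$. Let $R_{c,d}(x)$ be the number of regular visits of $x$ to $Q(c,d)$ before time $\tau^*(x)$.

\begin{lemma}\label{count} For small $r$ and all $t\ge0$,
$$\lambda\{x\in V:\ R_{c,d}(x)\ge t\}\le C_f\exp(-t\,\Theta^{-C}).$$
\end{lemma}

\begin{proof} Let $I=B(c,s)$ be any critical interval with $2r\le s\le r_0$ and $I^1\ne\emptyset$. Either $I^1$ has radius at most $s/2$, or it has radius $s_1\ge r$ and is $(s/s_1-1)$-periodic. In both cases $\sigma(I^1,I)\le C\Theta$. By Lemma \ref{succ}, every successor $I'$ of $I$ has $\Sigma(I')\le C\Theta^C$.

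Let $Q=Q(c,d)=Q_J$. We have $J\le C\log(2D)$ by Proposition \ref{nest}(b). Refine the sequence $Q_1\supset\dots\supset Q_J$ as follows: at each exceptional step $Q_{j+1}=Q_j^i$ with $i\ge2$, insert $Q_j^1$ and $Q_j^{i-1}$. Lemma \ref{climb} now applies to every pair of consecutive distinct intervals. By Proposition \ref{nest} and the previous paragraph, it gives $u\ge1/C$ for all pairs but a bounded number, and $u\ge\Theta^{-C}/C$ for the others.

Start from a regular pullback $(W,n)$ of $Q$. Apart from points that never come back, the climbing points form a disjoint union of regular pullbacks of the next interval up. We climb again from each of these, until we reach $Q_1$ and use Lemma \ref{top}. (If $J=0$ we use that lemma at once.) Each climb adds at most one visit to $Q$. The product of all the proportions is at least $u_*=\Theta^{-C}$ when $r$ is small. So a proportion at least $u_*$ of the points $x\in W$ visit $Q$ at most $C_fD$ times during $[n,\tau^*(x))$.

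Let $\mathcal W_j$ be the union of the pullbacks $(W,n)$, $W\subset V$, that correspond to a $j$-th regular visit to $Q$ and meet $\{\tau^*>n\}$. These pullbacks are disjoint, and $\{R_{c,d}\ge j\}\subset\mathcal W_j$. Let $T=\lceil C_fD\rceil+d_0+1$. If one of the points just described has a $(j+T)$-th regular visit $n'$, then $\tau^*\le n'-d_0$ at that point, and hence on the whole pullback of that visit. Therefore $\lambda(\mathcal W_{j+T})\le(1-u_*)\lambda(\mathcal W_j)$, and the lemma follows.
\end{proof}

\subsection{Step 4. Proof of Proposition \ref{tail}} Let $m\ge\Theta^2$, and let $x\in V$ be a point that is not deep, with $\tau^*(x)>m$. Its orbit visits $\bigcup_cN_c$ at least $m/(C_fD)$ times up to time $m$.

For each such visit $n$, pull back the piece of depth $d_0$ that contains $f^n(x)$. Let $i\le n$ be the first index at which the chain contains a critical point $c$. This member of the chain is $P_{d_0+n-i}(c)$. Let $d$ be maximal with $f^i(x)\in P_d(c)$. As $x$ is not deep, $P_d(c)\supset B(c,2r)$, so $n-i\le d<D$. The pullback of $P_d(c)$ along $x,\dots,f^i(x)$ has order zero.

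Let $Q=Q(c,d)$. By construction $Q\supset P_d(c)$ and $Q^1\subset P_{d+1}(c)$. So if $f^i(x)$ returns to $Q$, its return domain is a piece that does not contain $c$, and it lies in $P_d(c)$. By Lemma \ref{renew}, the next visit to $Q$ is regular. Thus at most $R_{c,d}(x)+1$ times $i$ give the same pair $(c,d)$.

Each $i$ comes from at most $D$ visits $n$, and there are at most $kD$ pairs. So $R_{c,d}(x)\ge m/(C_fD^3)-1$ for some pair. With Lemmas \ref{away} and \ref{count} we obtain, for small $r$,
$$\lambda\{x\in V:\ \tau(x)>m\}\le C_fm^Ar^\kappa+C_fmr+C_f\Theta\exp(-m\,\Theta^{-C}).$$
If $m\ge\Theta^{C+2}$, the last term is at most $C_fr$, because $\Theta\ge\log(1/r)/C_f$. The proposition follows after adjusting $A$ and $\kappa$.\qed

\section{Lower bounds for correlations}\label{traps}

\subsection{Almost periodic intervals} Let $\delta$ be given by Corollary \ref{bounds}. Let $B=B(c,s)$ be small and $\eps$-periodic with period $p$, where $\eps\le\delta/4$. Let $(W_i)_{i=0}^p$ be the chain with $W_p=B(c,(1+\delta)s)$ and $W_0\supset B$. Its \emph{$\zeta$-holes} are the intervals $B(e,\zeta s_e)$ such that $W_i=B(e,s_e)$ for some $i<p$. Let $G$ be the map $f^p$ written in the coordinate $t=\psi_c/s$. It is even, and $|G|\le1+\eps$ on $[-1,1]$.

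\begin{lemma}\label{rescale} The chain has order at most $k$. The map $G$ has $C^{1+\alpha}$ norm at most $C$ on $\{|t|\le1+1/C\}$. Moreover $|G'|\ge\zeta^C/C$ at points whose orbits avoid the $\zeta$-holes before time $p$.
\end{lemma}

\begin{proof} The first assertion follows from Corollary \ref{bounds} and Lemma \ref{order}. Let $J\supset B$ be the pullback of $B(c,(1+\delta/2)s)$. Lemma \ref{koebe}(a) gives $\sigma(B,J)\le C$. By \eqref{noper} we have $W_0\subset W_p$. So $\sigma(J,W_0)\ge1/C$, and Lemma \ref{koebe}(a) gives $|f^p(J)|\ge s/C$. Thus $J$ and $f^p(J)$ have lengths comparable to $s$, and Lemma \ref{koebe}(c) applies.
\end{proof}

\begin{proposition}\label{trap} There is $\gamma=1/C$ such that, if $\eps$ is small, the set
$$E=\{x\in B:\ f^{ip}(x)\in B\text{ whenever }0\le ip\le\eps^{-\gamma}\}$$
has measure at least $s/4$.
\end{proposition}

\begin{proof} Define $\omega$ by $\omega^{1+\alpha}=\eps$, and let $\xi=\omega^{\alpha/2}$. Then $\xi\omega=\eps/\xi$ is much larger than $\eps$. We claim that, for a large constant $C_1$,
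\begin{equation}\label{slow}
|t|<1,\quad|G'(t)|\ge\xi\quad\Longrightarrow\quad|G(t)|\le\max\{|t|+C_1\eps,\ 1-\xi\omega/2\}.
\end{equation}
Replacing $t$ by $-t$ and $G$ by $-G$ if necessary, we assume that $t\ge0$ and $G(t)\ge0$.

Suppose first that $G'(t)<0$ or that $t\le1-\omega$. Then we can move $t$ by $\omega$ in the direction in which $G$ increases, without leaving $[-1,1]$. This gives $G(t)+\xi\omega-C\eps\le1+\eps$, so $G(t)\le1-\xi\omega/2$.

In the remaining case $t>1-\omega$, and $G$ is increasing on $[t,1+\omega]$. Let $\Delta(y)=G(y)-y$, and suppose that $\Delta(t)>C_1\eps$. Since $\Delta(1)\le\eps$, we have $\Delta'\le-(C_1-1)\omega^\alpha$ somewhere in $[t,1]$. If $C_1$ is large, Lemma \ref{rescale} gives $\Delta'\le-\omega^\alpha$ on $[1,1+\omega]$. So $\Delta(1+\omega)\le0$, and $G$ maps $[t,1+\omega]$ into itself. This interval or its mirror image contradicts \eqref{noper}. The claim is proved.

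Choose $\zeta=C\xi^{1/C}$ so that the lower bound in Lemma \ref{rescale} equals $\xi$. Let $m=\eps^{-\gamma}$, with $\gamma$ so small that $mC_1\eps<\xi\omega/2$. By \eqref{slow}, every point of $B(c,s/2)$ that avoids the $\zeta$-holes up to time $m$ belongs to $E$.

By Lemma \ref{scales} there is a critical interval $Q\supset W_p$ of radius at most $Cs$. For each $W_i=B(e,s_e)$ there is also a critical interval $N_e\subset W_i$ of radius at least $s_e/C$. Since $f^{p-i}(N_e)\subset Q$ and $Q$ is nice, the components of $\bigcup_{n\ge0}f^{-n}(N_e)$ that meet $Q$ lie in $Q$. By Proposition \ref{hitting}, the points of $Q$ that enter a $\zeta$-hole by time $m$ have measure at most $Cm^A\zeta^\kappa s$. This is less than $s/4$ if $\gamma$ and $\eps$ are small, while $|B(c,s/2)|\ge s/2$.
\end{proof}

\subsection{The invariant density} The next lemma is well known; compare \cite{Le,R}.

\begin{lemma}\label{density} If $\mu$ is an acip and $\Cor_\mu(n)\to0$, then $\mu\ge\lambda/C_f$.
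\end{lemma}

\begin{proof} The system $(f,\mu)$ is exact, so it has positive entropy \cite{Ro}. By Ruelle's inequality \cite{Ru}, $\int\log|f'|\,d\mu>0$. In particular $\log\dist(\cdot,\Crit)$ is $\mu$-integrable. Along almost every backward orbit, the derivative therefore grows exponentially, while the distance to $\Crit$ decays subexponentially. So some neighbourhood of the starting point pulls back diffeomorphically along the whole backward orbit \cite{Le}.

It follows that there are an interval $I$ and a number $a>0$ with the following property. For each $n$, the pullbacks $(W,n)$ of $I$ that extend to order zero pullbacks of the tripled interval have total $\mu$-measure at least $a$. Their lengths tend to zero with $n$. Replacing the density of $\mu$ by its mean on each of them therefore changes it by $o(1)$ in $L^1$. By the Koebe principle, the image under $f^n$ of the modified measure has density at least $a/C_f$ on $I$. Since $\mu$ is invariant, its own density is bounded below on $I$. By topological exactness it is bounded below on $M$.
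\end{proof}

\subsection{Correlations}

\begin{proposition}\label{lower} If $\mu$ is an acip and $\Cor_\mu(n)\to0$, then for all small $r$
$$\Cor_\mu\big(\lfloor\Theta(r)^{\gamma/5}\rfloor\big)\ge r^2/C_f.$$
\end{proposition}

\begin{proof} Write $D=D(r)$ and $\Theta=\Theta(r)$. Suppose first that $D\ge\Theta^{\gamma/4}$. There is $n_0$ such that every interval of $\mu$-measure at least $1/2$ covers $M$ in $n_0$ iterates. So for $n=D-n_0-1$ and some $c$, the interval $f^n(B(c,r))$ has $\mu$-measure less than $1/2$. Let $\chi$ be the indicator function of its complement. Let $0\le\phi\le1$ be supported in $B(c,r)$ and equal to $1$ on $B(c,r/2)$, with Lipschitz constant at most $C/r$. Then $\phi\cdot\chi\circ f^n=0$, while $\int\phi\,d\mu\ge r/C_f$ by Lemma \ref{density}. Hence $\Cor_\mu(n)\ge r^2/C_f$.

Suppose now that $D<\Theta^{\gamma/4}$. Then some $B=B(c,s)$ with $s\ge r$ is $(2/\Theta)$-periodic. Its period $p$ is less than $D$, and $s\to0$ as $r\to0$. Let $n$ be a multiple of $p$ between $\Theta^{\gamma/4}$ and $2\Theta^{\gamma/4}$. Let $j=\lceil\log_2(1/r)\rceil\le C_fD$. For small $r$ we have $jn\le(\Theta/2)^\gamma$.

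Let $0\le\phi\le1$ be supported in $B(c,2s)$ and equal to $1$ on $B$, with Lipschitz constant at most $C/r$. We may assume that $\int\phi\,d\mu\le1/4$. For any $0\le\chi\le1$,
$$\int\phi\cdot\chi\circ f^n\,d\mu\le\frac14\int\chi\,d\mu+\frac Cr\Cor_\mu(n).$$
We apply this $j$ times. With the set $E$ of Proposition \ref{trap}, we obtain
$$\frac r{C_f}\le\mu(E)\le\int\prod_{i<j}\phi\circ f^{in}\,d\mu\le4^{-j}+\frac Cr\Cor_\mu(n).$$
Since $4^{-j}\le r^2$, again $\Cor_\mu(n)\ge r^2/C_f$. In both cases $n\ge\Theta^{\gamma/5}$, and $\Cor_\mu$ is non-increasing.
\end{proof}

\section{Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}\label{proofs}

Theorem \ref{thmC} follows from Proposition \ref{hitting}: fix $N$ and sum over the components $X$. For Theorem \ref{thmA} we use the following result, whose hypotheses were checked in Section \ref{induced}.

\begin{theorem}[{Young \cite[Theorems 1--3]{Y}}]\label{young} Let $F=f^\tau$ be a Markov map with full branches on $V$ and with the properties listed in Section \ref{induced}. If $\tau$ is integrable, then $f$ has an ergodic acip $\mu$ whose density is bounded below on $V$. If $\lambda\{\tau>m\}=O(m^{-\nu-1})$ with $\nu>0$, then $\Cor_\mu(n)=O(n^{-\nu})$. If $\lambda\{\tau>m\}=O(e^{-m^\nu})$ with $0<\nu<1$, then $\Cor_\mu(n)=O(e^{-n^{\nu'}})$ for all $\nu'<\nu$.
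\end{theorem}

The bounds in \cite{Y} are given for each pair of observables. They are uniform by the Banach--Steinhaus theorem.

\subsection{Proof of Theorem \ref{thmA}} Suppose that $\Theta(r)\le r^{-\eta}$ for small $r$. Proposition \ref{tail}, with $r=m^{-1/(A\eta)}$, gives
$$\lambda\{\tau>m\}=O\big(m^{A-\kappa/(A\eta)}\big).$$
For $\eta=\kappa/(A(A+2))$ the time $\tau$ is integrable, and Theorem \ref{young} gives an ergodic acip. By topological exactness it is equivalent to $\lambda$, and hence it is the only acip. This proves (3). Letting $\eta$ tend to $0$ shows that the condition in (1) is sufficient.

If $\Theta(r)\le(\log(1/r))^\nu$, we take $r=\exp(-m^{1/(A\nu)})$ instead. The tail is then stretched exponential, so the condition in (2) is sufficient.

Conversely, if $\mu$ is super-polynomially mixing, Proposition \ref{lower} gives $r^2=O(\Theta(r)^{-\nu})$ for every $\nu$. This is the condition in (1). If $\mu$ is stretched exponentially mixing, it gives $r^2=O(\exp(-\Theta(r)^\nu))$ for some $\nu>0$. This implies the condition in (2).\qed

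\subsection{Proof of Theorem \ref{thmB}} Let $h$ be a quasisymmetric conjugacy between $f$ and $\tilde f$. It maps turning points to turning points. It also preserves symmetric neighbourhoods, since these are the small intervals around a turning point whose endpoints have the same image.

Quasisymmetry gives constants $K,a>0$ such that $|h(I')|/|h(I)|\le K(|I'|/|I|)^a$ for all intervals $I'\subset I$, and likewise for $h^{-1}$. So $h$ and $h^{-1}$ change the radius $s$, and the number $\eps$ of an $\eps$-periodic interval, by at most a power. Covering times are preserved. Hence there is $K'$ such that $\tilde\Theta(r)\le\Theta(r^{K'})^{K'}$ for small $r$, and symmetrically. The conditions in Theorem \ref{thmA}(1) and (2) are therefore preserved.

For the second assertion we use \cite[Theorem 1.2]{CS}. It concerns topologically conjugate $C^3$ maps of the circle or the interval that have critical points, all of integer order, and no parabolic cycles. It states that if the conjugacy is a bijection between the critical sets and preserves the orders, then the maps are quasisymmetrically conjugate.\qed

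\appendix

\section{Bimodal circle maps}

We prove Corollary \ref{corD}. Maps in $\Bimod$ are topologically exact \cite[Appendix A]{CGP}, so $f\in\Mult$. We treat the local maximum $c=c^+$ and write $q_n=q_n^+$; the minimum $c^-$ is symmetric. Let $d^+$ be the first point after $c^-$ at which a lift of $f$ takes the same value as at $c^+$, and let $\mathbb I^+=[c^+,d^+]$. We use three facts from \cite[Section 2]{CGP}; the last is due to Graczyk \cite{G}.
\begin{itemize}
\item $f^n(c)\notin\mathbb I^+$ for $n\ge1$.
\item The interval from $f^{q_{2j-1}}(c)$ to $c$ contains an interval that $f^{q_{2j}}$ maps onto $\mathbb I^+$.
\item $|\log\dist(f^{q_{2j-1}}(c),c)|\ge(1+1/\ell)^j/C_f$.
\end{itemize}

\subsection{Covering times} By the last two facts, $B(c,r)$ covers the circle in time $q_{2j}+C_f$, for some $j$ with $(1+1/\ell)^j\le C_f\log(1/r)$.

The Diophantine condition reads $q_{n+1}\le C_fq_n^{1+\beta}$, where $\beta$ is now the exponent in the statement. It gives $\log q_{2j}\le C_f(1+\beta)^{2j}$, and so $\log D(r)=o(\log(1/r))$. If $\log q_n=O(n)$, then $D(r)$ is at most a power of $\log(1/r)$.

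\subsection{Almost periodic intervals} Let $B=B(c,s)$, $s\ge r$, be $\eps$-periodic with period $p$ and with $\eps$ small. By induction, for $1\le i\le p$ the short interval $f^i(B)$ has right endpoint $f^i(c)\notin\mathbb I^+$, and so it avoids $[c^+,c^-]$. Hence the map $G$ of Section \ref{traps} is negative on $[0,1]$, and $|G|$ is increasing there. By \eqref{noper}, $\Delta(t)=-G(t)-t$ is positive on $(0,1]$. Also $\Delta(1)\le\eps$.

Let $\omega^{1+\alpha}=\eps$. Then $\Delta'\le\omega^\alpha$ somewhere in $[1-\omega,1]$. By Lemma \ref{rescale}, $\Delta\le C\eps$ and $G<0$ on $[1,1+\omega]$. Thus
$$|G(t)|\le\max\{1,|t|\}+C\eps\qquad\text{for }|t|\le1+\omega.$$
So $f^{ip}(B)\subset B(c,2s)$ for $i\le\omega/(C\eps)$, and $D(r)\ge\eps^{-\alpha/(1+\alpha)}/C$.

It follows that $\Theta(r)$ is at most a power of $D(r)$ for small $r$. The corollary now follows from Theorem \ref{thmA}.\qed

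\end{document}
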